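\documentclass{amsart}
\usepackage{amssymb,amsmath,parskip}
\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\Im{\operatorname{Im}}
\def\tb{\operatorname{tb}}
\def\rot{\operatorname{rot}}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\OO{\mathcal O}
\def\FK{\mathcal{FK}}
\def\FC{\mathcal{FC}}
\def\LC{\mathcal{LC}}
\def\VK{\mathcal{VK}}

\begin{document}

\title{Loose Legendrian Knots Without a Common Overtwisted Disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cahn and Chernov classified the Legendrian knots that avoid a fixed overtwisted disk. For all but finitely many overtwisted contact structures on any closed $3$-manifold, we show that any two overtwisted disks are contact isotopic, and we classify all loose knots up to Legendrian isotopy with no disk fixed. In the remaining contact structures exactly one further invariant is needed. Such structures, previously known only on $S^3$, exist on every manifold that carries a contact structure with nonzero mod $2$ Ozsv\'ath--Szab\'o invariant. Finally, we show that every positive integer occurs as the index in the Cahn--Chernov classification.
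\end{abstract}

\maketitle

\section{Introduction}

Manifolds, knots and isotopies are smooth, and knots are oriented. The letter $M$ denotes a closed, connected, oriented $3$-manifold, and $\xi$ a positive contact structure on $M$ with a coorienting vector field $V$. A Legendrian knot is {\it loose} if its complement contains an overtwisted disk.

The {\it generalized botany problem} of Cahn and Chernov \cite{CC} asks for the Legendrian knot types that lie in a given framed isotopy class $\FK$ and a given homotopy class $\LC$ of Legendrian immersions. Let $\FC$ be the component of the space of framed immersions containing $\FK$. A loop of curves sweeps out a torus, and half the value of the Euler class $e(\xi)$ on this torus defines homomorphisms
$$\bar h_V:\pi_1(\FC)\to\Z,\qquad \bar i_V:\pi_1(\FK)\to\Z .$$
The main theorem of \cite{CC} extends work of Dymara \cite{Dy1} and Ding--Geiges \cite{DG1}. It says that two Legendrian knots in $\FK\cap\LC$ are Legendrian isotopic if $\Im\bar i_V=\Im\bar h_V$ and {\it a single overtwisted disk is disjoint from both of them}.

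The last hypothesis is a condition on the pair of knots, so that theorem does not say how many loose knots there are. A fixed disk is also required in the $h$-principles of \cite{CP,CE}, while the results of \cite{EF,Et2} that do not fix a disk are mainly up to contactomorphism. Call an overtwisted contact structure {\it disk-simple} if any two of its overtwisted disks are related by a contact isotopy. For such a structure the hypothesis can be dropped.

Disk-simplicity has been decided in two situations. Vogel \cite{Vo}, proving statements attributed to Chekanov, showed that every overtwisted structure on $S^3$ is disk-simple except the one with Hopf invariant $-1$, which we denote $\xi_{-1}$. Fern\'andez \cite{Fe} showed that $\xi$ is disk-simple if $e(\xi)$ violates Eliashberg's inequality on some closed surface. His condition forces $e(\xi)$ to have infinite order. It therefore leaves open infinitely many structures on each $M\ne S^3$, and all of them if $M$ is a rational homology sphere. Farias, Fern\'andez, Presas and S\'anchez-Arellano \cite{FFPS} ask whether disk-simplicity fails on any manifold other than $S^3$.

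Our main result removes both hypotheses of the Cahn--Chernov theorem.

\begin{introthm}[cf. Theorem \ref{class.thm}]\label{A}
For all but finitely many isotopy classes of overtwisted contact structures $\xi$ on $M$, the following holds. Whenever $\FK\cap\LC$ is nonempty, the Legendrian isotopy classes of loose knots in $\FK\cap\LC$ form a torsor over $\Im\bar h_V/\Im\bar i_V$.
\end{introthm}

If $M$ is a rational homology sphere, for example, then $\bar h_V=0$, and a loose knot in one of these structures is determined by $\FK$ and $\LC$. Theorem \ref{A} rests on a finiteness theorem.

\begin{introthm}[cf. Theorem \ref{finite.thm}]\label{B}
Up to isotopy, only finitely many overtwisted contact structures on $M$ fail to be disk-simple.
\end{introthm}

Colin, Giroux and Honda \cite{CGH} proved that tight structures lie in finitely many homotopy classes by putting them in normal form with respect to a triangulation. We show that two nonisotopic overtwisted disks force a similar normal form. It appears during a sweep of the $2$-skeleton from a position missing one disk to a position missing the other. The model for this argument is the theory of almost normal Heegaard surfaces of Rubinstein and Stocking \cite{St}.

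One might hope that $(S^3,\xi_{-1})$ is the only exception. This is false, which answers the question of \cite{FFPS}.

\begin{introthm}[cf. Theorem \ref{floer.thm}]\label{C}
If the Ozsv\'ath--Szab\'o invariant of $(M,\xi_0)$ is nonzero in $\widehat{HF}(-M;\Z/2)$, then $\xi_0\#\xi_{-1}$ is not disk-simple.
\end{introthm}

This applies to every Stein fillable $\xi_0$ \cite{OS}. The lens space $L(p,1)$ carries $p-1$ pairwise nonhomotopic such structures \cite{Ho1}, so there is no bound on the number of exceptions that is independent of $M$.

Next we treat the exceptions. Let $\OO(\xi)$ be the set of contact isotopy classes of overtwisted disks. For a Legendrian knot $L$, let $\OO_L\subset\OO(\xi)$ consist of the classes with a representative disjoint from $L$.

\begin{introthm}[cf. Theorem \ref{class.thm}]\label{D}
Suppose that $\xi$ is overtwisted and not disk-simple. Then $\bar h_V=0$ for every $\FC$, and $(\FK,\LC,\OO_L)$ is a complete invariant of a loose knot $L$. If $L\in\FK\cap\LC$ has a Seifert surface $\Sigma$ with $\tb(L)+|\rot(L)|>-\chi(\Sigma)$, then the loose knot types in $\FK\cap\LC$ are in bijection with $\OO(\xi)$.
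\end{introthm}

So the conclusion of Theorem \ref{A} holds exactly when $\xi$ is disk-simple, and otherwise it fails in every zero-homologous knot type. We do not determine the finite set of exceptions on a given $M\neq S^3$, nor the size of $\OO(\xi)$ for them.

Cahn and Chernov ask whether the index of $\Im\bar i_V$ in $\Im\bar h_V$ can be different from $1$ and $\infty$. It can be arbitrary.

\begin{introthm}[cf. Theorem \ref{index.thm}]\label{E}
Let $F$ be a closed oriented surface of genus at least $2$. For every $n\ge1$ there are a contact structure on $F\times S^1$ and classes $\FK$, $\LC$ such that this index is $n$ and $\FK\cap\LC$ contains exactly $n$ loose Legendrian knot types.
\end{introthm}

Section \ref{disks.sec} collects elementary facts on overtwisted disks. Sections \ref{skeleta.sec}--\ref{finite.sec} prove Theorem \ref{B}, and Section \ref{floer.sec} proves Theorem \ref{C}. The statements about knots are derived in Section \ref{knots.sec}. The standard results labeled (A1)--(A8) are stated in the appendix.

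\section{Basic Properties of Overtwisted Disks}\label{disks.sec}

An {\it overtwisted disk} is an embedded disk with the contact germ of $\{z=0,\ r\le\pi\}$ in $\ker(\cos r\,dz+r\sin r\,d\theta)$. Translating in $z$ gives disjoint parallel copies of it. Isotopy of overtwisted disks always means ambient contact isotopy. We call the class of a disk in $\OO(\xi)$ its {\it color}. The colors of a subset of $M$ are those of the overtwisted disks in its interior.

\begin{lem}\label{disks.lem}
\begin{enumerate}
\item Two overtwisted disks have the same color if and only if they are the ends of a finite chain of overtwisted disks in which consecutive disks are disjoint.
\item If $B$ is a tight ball with convex boundary, then $M\setminus B$ has every color. Hence a contactomorphism supported in $B$ preserves colors.
\end{enumerate}
\end{lem}

\begin{proof}
(1) During a short part of an isotopy, a disk stays disjoint from a fixed parallel copy. So an isotopy yields a chain.

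That disjoint disks $D,D'$ are isotopic is due to Dymara \cite[Proposition 3.4]{Dy2}, and we recall the argument. Take a third disk $D''$ disjoint from both. Choose a smooth isotopy $\phi_t$, supported off $D''$ and preserving $\xi$ at the center of $D$, such that $\phi_1$ is a contactomorphism of the germ of $D$ onto that of $D'$. The path $\phi_t^*\xi$ is constant near $D''$, and near $D$ it is a contractible loop of plane fields. By Eliashberg's parametric $h$-principle \cite{El1}, it is homotopic rel endpoints, through contact structures, to a path that is constant near $D$. Gray's theorem now gives a contact isotopy from $D$ to $D'$.

(2) By (A1), a contact isotopy shrinks $B$ into any neighborhood of any of its interior points. So $B$ can be displaced from any disk.
\end{proof}

\begin{lem}\label{ball.lem}
Let $B\subset M$ be a ball with convex boundary and connected dividing set. If $B$ has two colors, then capping $B$ with a tight ball gives $(S^3,\xi_{-1})$.
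\end{lem}

\begin{proof}
Otherwise, by (A7), any two overtwisted disks in $B$ are joined by a chain in the capped sphere. Shrink the cap toward a point that lies on no disk of the chain, by a contact isotopy fixing the two given disks. The inverse isotopy moves the chain into $B$, so the two disks have the same color.
\end{proof}

The next lemma is contained in the results of Fern\'andez \cite{Fe}. We include a short proof.

\begin{lem}\label{benn.lem}
Let $\Sigma\subset M$ be a connected oriented surface. Assume either that $\Sigma$ is closed and $|e(\xi)[\Sigma]|>\max(0,-\chi(\Sigma))$, or that $\partial\Sigma$ is a Legendrian knot with $\tb<0$ and $\tb+|\rot|>-\chi(\Sigma)$. Then $M\setminus\partial\Sigma$ has exactly one color.
\end{lem}

\begin{proof}
Make $\Sigma$ convex near its boundary, and let $\Sigma'$ be isotopic to $\Sigma$ rel a neighborhood of $\partial\Sigma$. Then $\Sigma'$ has a disjoint parallel copy satisfying the same hypothesis. By the inequalities of \cite{El2}, every neighborhood of either surface is overtwisted. So $M\setminus\Sigma'$ contains overtwisted disks, and any two of them are disjoint from a third one near $\Sigma'$. Thus $M\setminus\Sigma'$ has exactly one color. This color is locally constant as $\Sigma'$ moves, hence constant. Every disk in $M\setminus\partial\Sigma$ is missed by some $\Sigma'$.
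\end{proof}

\section{Legendrian Skeleta and Their Bypasses}\label{skeleta.sec}

\subsection{Skeleta}
Fix a simplicial triangulation of $M$. Let $N$ be a regular neighborhood of its $1$-skeleton, made of a ball at each vertex and a tube $N_e=D^2\times[0,1]$ for each edge $e$. The $2$-simplices meet the tubes in radial rectangles. Their parts outside $N$ are the {\it standard faces}. Segments $\{pt\}\times[0,1]$ in a tube are called {\it vertical}.

For each family $n=(n_e)$ of positive integers, fix a contact structure $\zeta_n$ near $N$ which makes $N$ a standard neighborhood of a Legendrian graph. On the vertex balls it is independent of $n$. On and near $N_e$ it is
$$\ker\big(\cos\theta_e(z)\,dx-\sin\theta_e(z)\,dy\big),\qquad \theta_e'>0,\quad \theta_e(1)-\theta_e(0)=2\pi n_e .$$
We arrange that $\partial N$ is convex and that the standard faces have Legendrian boundary.

A {\it skeleton} for $\xi$ is a diffeomorphism of $M$, isotopic to the identity, that pulls $\xi$ back to some $\zeta_n$ near $N$. We use it to identify $N$ with its image. Its {\it weight} is $\sum n_e$, and its {\it exterior} is $H=M\setminus\operatorname{int}N$.

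\begin{lem}\label{start.lem}
If $\xi$ is overtwisted and not disk-simple, then some skeleton has an exterior with at least two colors.
\end{lem}

\begin{proof}
Let $D_0,D_1$ have different colors. Embed the vertex balls as small Darboux balls away from both disks. For $j=0,1$, complete them to a Legendrian copy of the $1$-skeleton that misses $D_j$, the two copies being smoothly isotopic rel the vertex balls. By (A5), the copies become contact isotopic after small stabilizations. The complement of either copy then has both colors. After further stabilizations every edge has $n_e\geq1$, and a thin standard neighborhood is the required skeleton.
\end{proof}

\subsection{Bypasses along a tube}
View $N_e$ from outside, with the $z$-axis pointing up. Its dividing set consists of two helices rising to the left. A generic vertical segment $\ell\subset\partial N$ meets them in points $p_1,\dots,p_{2n_e}$, numbered upward. Cutting the dividing set at $p_i$ creates two ends, $i^+$ on the left and $i^-$ on the right. Around the tube, $i^+$ is joined to $(i+2)^-$.

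A {\it triple} is a subarc $[p_i,p_{i+2}]$ of such a segment. We shift indices freely. Attaching a bypass from outside $N$ along $[p_1,p_3]$ replaces the connections $1^-1^+$, $2^-2^+$, $3^-3^+$ by
\begin{equation}\label{move}
1^-3^+,\qquad 1^+2^+,\qquad 2^-3^- .
\end{equation}

\begin{lem}\label{tube.lem}
\begin{enumerate}
\item If $n_e\ge2$, attaching a bypass to $N$ along a triple of $N_e$ gives a skeleton in which $n_e$ is lowered by one.
\item Attach two disjoint bypasses to $N$ along triples on tubes with $n_e\ge3$. Then the result is a skeleton, or else its complement is overtwisted.
\end{enumerate}
\end{lem}

\begin{proof}
(1) After the move \eqref{move}, one strand runs through $1^-,3^+$ and the other through $2^-,3^-,1^+,2^+,4^-$. So we get two helices with one turn fewer. The bypass is trivial for the ball $N_e$, so the new tube is tight by (A3). By (A1) we have a skeleton, after adjusting the boundary within an invariant neighborhood. Such an adjustment does not change the colors of the exterior.

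(2) We may assume that the triples lie on different vertical segments $\ell,\ell'$ of the same tube, since otherwise we apply (1) twice. Number the points so that a helix followed to the left passes through $p_i,p'_i,p_{i+2}$ in turn. Let the triples be $[p_1,p_3]$ and $[p'_j,p'_{j+2}]$.

If $|j|\ge2$, the triples can be slid along the helices into disjoint subannuli, and each move removes one turn. If $j=\pm1$, they are parallel, and applying \eqref{move} twice in parallel gives \eqref{move} again. In both cases we get a skeleton as in (1). If $j=0$, the arc $1^+2^+$ created at $\ell$ and the arc $1^-2^-$ created at $\ell'$ form a contractible closed curve. Then the complement is overtwisted by (A2).
\end{proof}

\subsection{The defect}
Let $B\subset H$ be a ball with convex boundary and connected dividing set $\gamma$, and suppose that $\partial B$ coincides with $\partial N$ near $\ell$. Given consecutive points $p_1,\dots,p_k$, the arcs of $\gamma\setminus\{p_1,\dots,p_k\}$ pair off the $2k$ ends. Since $\gamma$ crosses $\ell$ in alternating directions, there are two possibilities for $k=3$:
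$$\text{{\it good}: }\ 1^-3^+,\ 1^+2^+,\ 2^-3^-;\qquad\quad \text{{\it bad}: }\ 1^+3^-,\ 1^-2^-,\ 2^+3^+ .$$
The move \eqref{move} leaves $\gamma$ connected exactly when the triple is bad. By (A3), a bad triple has a bypass in an arbitrarily thin collar of $\partial B$ in $B$. By (A2), a good triple has no bypass in $B$ if $B$ is tight.

\begin{lem}\label{spiral.lem}
If $k\geq 3$ and all triples in $[p_1,p_k]$ are good, then the pairing is
$$1^+2^+,\qquad i^-(i+2)^+\quad(1\le i\le k-2),\qquad (k-1)^-k^- .$$
If the next triple $[p_{k-1},p_{k+1}]$ is bad, then $p_{k+1}$ lies on the arc $(k-2)^-k^+$. Symmetrically, if $[p_0,p_2]$ is bad, then $p_0$ lies on the arc $1^-3^+$.
\end{lem}

\begin{proof}
Use induction on $k$. The chords $[p_{k-2},p_{k-1}]$ and $[p_k,p_{k+1}]$ are disjoint and lie in the same disk of $\partial B\setminus\gamma$. So $p_{k+1}$ lies on $(k-1)^-k^-$ or on $(k-2)^-k^+$. In the first case the new triple is good and the pattern continues. In the second case it is bad.
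\end{proof}

The {\it defect} of $(\ell,B)$ is the number of $i\in\{1,\dots,2n_e-2\}$ such that no arc of $\gamma\setminus\ell$ joins $i^-$ to $(i+2)^+$. We use three of its properties.
\begin{itemize}
\item If the defect is positive, there is a bad triple, by Lemma \ref{spiral.lem}.
\item If the defect is at least $4$, then $n_e\ge3$.
\item A bypass move on $\partial B$ away from $\ell$ that keeps $\gamma$ connected changes the defect by at most $3$, since it involves at most three arcs of $\gamma\setminus\ell$.
\end{itemize}

\begin{lem}\label{consec.lem}
Suppose $B$ is tight. Two successive bad triples on $\ell$ have disjoint bypasses in $B$, after the second is moved to a suitable nearby vertical segment.
\end{lem}

\begin{proof}
By (A3), it suffices to check that $\gamma$ is still connected after both moves. Let the triples be $[p_1,p_3]$ and $[p_{k-2},p_k]$, with all triples between them good.

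If $k\ge6$, apply Lemma \ref{spiral.lem} to $[p_2,p_{k-1}]$. It shows that the pairing contains $1^-2^-$, $2^+3^+$, $(k-2)^-(k-1)^-$ and $(k-1)^+k^+$. So the first move only reroutes an arc from $1^+$ to $3^-$, and the second reroutes a disjoint arc.

If $k=4$, the pairing is the mirror image of the one in Lemma \ref{spiral.lem}. If $k=5$, both $p_1$ and $p_5$ lie on the arc $2^-4^+$ of the good triple $[p_2,p_4]$, in one of two orders. The table lists these three cases, the side to which we move the second triple, and the connections produced by the two moves.
$$
\begin{array}{l|c|l}
\text{pairing}&\text{side}&\text{new connections}\\ \hline
1^+3^-,\,2^+4^-,\,1^-2^-,\,3^+4^+&\text{left}&1^-4^-,\,1^+4^+,\,2^-3^-,\,2^+3^+\\
2^+3^+,\,3^-4^-,\,1^-2^-,\,1^+5^-,\,4^+5^+&\text{left}&1^-5^+,\,1^+2^+,\,2^-3^-,\,3^+4^+,\,4^-5^-\\
2^+3^+,\,3^-4^-,\,2^-5^-,\,1^-5^+,\,1^+4^+&\text{right}&1^-3^+,\,2^-4^+,\,3^-5^+,\,1^+2^+,\,4^-5^-
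\end{array}
$$
In each row the two lists form a single cycle.
\end{proof}

\section{The Normal Form}\label{sweep.sec}

A {\it system of faces} for a skeleton is a family of disjoint convex disks in $H$ that is isotopic rel boundary to the standard faces. A {\it cut} of $(M,\xi)$ consists of a skeleton, a system of faces, and at most one bypass layer attached to one of the faces. Its {\it cells} are the remaining pieces of $H$, with corners rounded. They are balls with convex boundary, one for each tetrahedron.

A cell meets each of six tubes in a {\it strip}, and we fix a generic vertical segment $\ell$ in each strip. If the dividing set of the cell is connected, this defines the defect of the strip. A cut is {\it reduced} if all its cells are tight and all its strips have defect at most $6$.

\begin{prop}\label{sweep.prop}
Suppose $\xi$ is overtwisted and not disk-simple. Then either $\xi$ has a reduced cut, or $\xi=\xi'\#\xi_{-1}$ where $\xi'$ has a reduced cut.
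\end{prop}

\begin{proof}
Suppose first that some skeleton has a tight exterior. Take such a skeleton of least weight, with any system of faces. A strip of defect more than $6$ would give a bypass, and hence a skeleton of smaller weight with tight exterior. So this cut is reduced.

From now on every exterior is overtwisted, and we assume that $\xi$ has no reduced cut. By Lemma \ref{start.lem}, we can choose a skeleton $N$ of least weight among those whose exterior has at least two colors.

{\it Step 1: coloring the strips.} Attach a bypass to $N$ along a triple on a tube with $n_e\ge3$. The new exterior is overtwisted, and by minimality it has exactly one color. Call this the color of the bypass. Disjoint bypasses have the same color, because by Lemma \ref{tube.lem}(2) some overtwisted disk survives both attachments.

Let $B$ be a tight cell of a cut with skeleton $N$, and let $\ell$ lie in a strip of $B$ with $n_e\geq 3$. Consider two bypasses in $B$ along the same triple of $\ell$, or along parallel copies of it. Each splits $B$ into two tight balls, and the dividing sets are the same for both. By (A1) the two attachments differ by a contactomorphism supported in $B$, so they have the same color by Lemma \ref{disks.lem}(2). Lemma \ref{consec.lem} now shows that all bypasses in $B$ along triples of $\ell$ have the same color. When there are any, we call it the color of the strip.

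Call a strip {\it heavy} if its defect is at least $4$. We claim that in a cut with tight cells, all heavy strips have the same color. If two heavy strips lie on different cells, their bypasses are disjoint. If they lie on the same cell, remove from that cell a bypass for the first. The second strip still has positive defect, so it has a bypass disjoint from the one removed.

{\it Step 2: a system of faces with two colors.} Suppose that the union of the cells of some system of faces has two colors. By Lemma \ref{disks.lem}(1), exactly one cell $B$ is overtwisted. The dividing set of $\partial B$ is connected, since otherwise (A2) gives an overtwisted disk near $\partial B$ that is disjoint from any two given disks in $B$.

No strip has defect more than $6$. Indeed, a bypass in a thin collar of the boundary of a cell would miss two disks of different colors, contrary to minimality. Replacing $\xi|_B$ by a tight structure therefore gives a contact structure $\xi'$ with a reduced cut. By Lemma \ref{ball.lem}, $\xi=\xi'\#\xi_{-1}$, and we are done.

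{\it Step 3: the sweep.} Assume now that the case of Step 2 never occurs. We derive a contradiction. Take disks $D,D'\subset\operatorname{int}H$ of different colors. There is a system of faces $F_0$ missing $D$, and a system $F_m$ missing $D'$. By (A4) they are joined by systems $F_0,\dots,F_m$ such that consecutive systems differ by one bypass layer on one face.

Let $X_i$ be the union of the cells of $F_i$. If $X_i$ is overtwisted, let $\kappa_i$ be its color. If $X_i$ is tight, it has heavy strips because the cut is not reduced, and we let $\kappa_i$ be their color. Then $\kappa_0\ne\kappa_m$, so it suffices to prove that $\kappa_i=\kappa_{i+1}$.

Let $Y$ be the union of the cells of the cut formed by $F_i$, $F_{i+1}$ and the layer between them. Each of $X_i$ and $X_{i+1}$ is obtained from $Y$ by attaching a bypass to one cell from the outside, along an arc in a face. If $Y$ is overtwisted, its color is both $\kappa_i$ and $\kappa_{i+1}$. Otherwise $Y$ has a strip $s$ of defect at least $7$. We show that the color of $s$ is $\kappa_i$. By symmetry it is then also $\kappa_{i+1}$.

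If $X_i$ is tight, then $s$ is heavy in $X_i$. A bypass for $s$ in $Y$ is also one in $X_i$, so its color is $\kappa_i$.

If $X_i$ is overtwisted, let $B$ be the cell of $Y$ and $a\subset\partial B$ the arc along which the bypass is attached. This bypass is not trivial. So by (A3) there is a trivial bypass along $a$ inside $B$, and a small neighborhood of the two bypasses contains an overtwisted disk $D''\subset X_i$. Remove from $B$ the layer of the inner bypass. What remains of $Y$ is tight, and we may take $D''$ disjoint from it. The strip $s$ still has defect at least $4$ there. Hence $s$ has a bypass in $Y$ that misses $D''$, and its color is that of $D''$, namely $\kappa_i$.
\end{proof}

\section{The Finiteness Theorem}\label{finite.sec}

The fibered prisms in the next proof are those of \cite{CGH}. The results of that paper concern tight structures, so we give a complete argument.

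\begin{prop}\label{finite.prop}
The contact structures on $M$ that have a reduced cut lie in finitely many homotopy classes of plane fields.
\end{prop}

\begin{proof}
Here ``bounded'' means bounded in terms of the triangulation alone, and vector fields are only required to be continuous.

After an isotopy, the skeleton and the faces are the standard ones. If there is a bypass layer, shrink it to a ball $E$ in which $\xi$ and the two copies of the face form a fixed local model, with the copies coinciding outside $E$. This changes neither the dividing sets nor the tightness of the cells. Along the tubes, round the corners of the cells using vertical segments, and add the pieces cut off to the tubes.

{\it Step 1: prisms.} Let $B$ be a cell with dividing curve $\gamma$. Let $\Omega\subset\partial B$ consist of the four parts next to the vertex balls and the part in $E$. It meets $\gamma$ in a bounded number of arcs.

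A {\it return arc} of one of the six segments $\ell$ is the closure of a component of $\gamma\setminus\ell$. It is {\it standard}, and is denoted $a_i$, if it joins $i^-$ to $(i+2)^+$. Each segment has at most $8$ nonstandard return arcs. Call $a_i$ {\it clean} if it misses $\Omega$ and contains no endpoint of a nonstandard return arc of any of the six segments. All but a bounded number of return arcs are clean.

A clean arc $a_i$ crosses each other segment $\ell'$ at most once. Otherwise it contains a standard return arc $a'_j$ of $\ell'$. All its crossings with $\ell'$ have indices of the same parity, so it misses $p'_{j+1}$. The closed curves $a_i\cup[p_i,p_{i+2}]$ and $a'_j\cup[p'_j,p'_{j+2}]$ then meet exactly in $a'_j$, and they cross there. This is impossible on a sphere. Thus a clean arc runs once around the boundary of a normal triangle or quadrilateral of the tetrahedron.

If $a_i$ and $a_{i+1}$ are clean, then together with two subarcs of $\ell$ they bound a rectangular component of $\partial B\setminus(\gamma\cup\ell)$. Call this rectangle clean if it misses $\Omega$, as all but a bounded number do. Order the six segments. {\it Keep} a clean rectangle of $\ell$ if it meets no earlier segment.

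Kept rectangles of different segments have disjoint interiors. Otherwise the rectangle of the later segment would lie inside the other one, and a side of that one would cross the later segment twice.

The kept rectangles cover all but a bounded number of the crossings of $\gamma$ with the six segments. To see this, let $q$ be a crossing such that every return arc ending within four crossings of $q$ is a side of a clean rectangle. Among the sides of clean rectangles through $q$, take one belonging to the earliest possible segment. If it crossed an earlier segment, a return arc from that crossing would pass through $q$, contrary to our choice. So its rectangle is kept.

Adjacent clean rectangles meet the same segments, so the kept ones form a bounded number of runs of consecutive rectangles. Discard the short runs and trim the others. We obtain a bounded number of disjoint annuli in $\partial B$, each meeting $\gamma$ in two spiralling arcs whose endpoints lie in strips. Outside these annuli, $\gamma$ has a bounded number of arcs in each strip and each face.

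Extend the vertical segments of the tubes to a fibration of the annuli by intervals transverse to $\gamma$. Where annuli of adjacent cells overlap in a face, use the same fibers. Fill the annuli with disjoint {\it prisms} $\Delta\times[0,1]\subset B$ extending the fibration, where $\Delta$ is a disk. Choose the height function so that it is monotone on both arcs of $\gamma$. Standard arcs join $i^-$ to $(i+2)^+$, and the side $-$ is on the left when seen from outside $B$. Hence, seen from outside $B$, {\it both arcs rise to the left}.

Let $P$ be the union of all tubes and prisms, and let $X$ be the line field on $P$ tangent to the fibers.

{\it Step 2: a vector field nowhere tangent to $X$.} Let $R_\pm$ be the positive and negative regions of $\partial B$, and orient $\gamma$ as $\partial R_+$. Call a vector field along $\partial B$ {\it adapted} if
\begin{itemize}
\item it points out of $B$ on $R_+$ and into $B$ on $R_-$;
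\item along $\gamma$ it is tangent to $\partial B$, and it either points into $R_+$ or is positively tangent to $\gamma$.
\end{itemize}
Adapted fields are nowhere zero and form a convex set.

Choose a vector field $v$ on $M$ that is positively transverse to $\xi$, adapted along each cell, and tangent to the dividing curves. This is possible because these curves are positively transverse to $\xi$ and all the conditions are convex. The field $v$ is nowhere tangent to $X$ on the tubes, where $X$ is Legendrian. The same holds on the annuli, where $X$ is tangent to $\partial B$ and transverse to $\gamma$.

For each cell choose an orientation-preserving diffeomorphism $\psi$ onto the unit ball that takes $R_+$ to the upper hemisphere, and takes each disk $\Delta\times\{t\}$ into a plane parallel to the $z$-axis. It exists because the boundaries of these disjoint disks each meet $\gamma$ twice. Put $w=\psi^*\partial_z$. This field is adapted, and it is tangent to the disks $\Delta\times\{t\}$.

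The field $w$ is positively transverse to $\psi^*\ker(dz+r^2d\theta)$, a tight structure with dividing set $\gamma$. By (A1), $\xi|_B$ can be deformed to that structure while keeping this dividing set. So $v|_B$ is homotopic to $w$ through nowhere-zero fields adapted along $\partial B$. By convexity, $v$ is then homotopic on $M$ to the following field $u$. It equals $v$ outside the cells, passes linearly from $v$ to $w$ in a thin collar inside each $\partial B$, and equals $w$ on the rest of $B$.

The field $u$ is nowhere tangent to $X$ on $P$. For thin collars, it suffices to check that no convex combination of $v$ and $w$ is tangent to $X$ at a point of an annulus. Off $\gamma$, such combinations are transverse to $\partial B$. On $\gamma$, the vector $v$ is positively tangent to $\gamma$, while $w$ is horizontal and points into $R_+$, which lies to the left of $\gamma$. As the arcs rise to the left, $v$ and $w$ point to the same side of $X$.

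{\it Step 3: comparison.} The {\it pattern} of the cut consists of $E$, the fibered set $P$, and the signed dividing sets of the cells outside their annuli. It is described by a bounded number of arcs, with a bounded number of crossings, in each strip and face. So there are finitely many patterns, up to isotopies that fix the vertex balls and preserve the faces and the fibered tubes.

Suppose $\xi$ and $\xi'$ have the same pattern, and construct $u$ and $u'$ as above. The dividing curves of a cell for $\xi$ and for $\xi'$ differ only by twisting the prisms. So we may take $\psi=\psi'$, and hence $w=w'$, outside the prisms. On the vertex balls and on $E$, the fields $v$ and $v'$ are positively transverse to the same planes. On $\partial B$ minus its annuli, they are adapted and positively tangent to the same arcs. It follows that on the closure of $M\setminus P$ no convex combination of $u$ and $u'$ is zero or tangent to $X$. After a linear homotopy we may therefore assume that $u=u'$ off $P$, with both fields still nowhere tangent to $X$ on $P$.

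Fix an orthonormal trivialization of $TM$. Define $g:M\to SO(3)$ to be the identity off $P$, and on $P$ to be the rotation about $X$ that turns the projection of $u$ to $X^\perp$ into the direction of the projection of $u'$. Then $u'$ is linearly homotopic to $gu$.

On $P$, let $r$ be the half-turn about the projection of $u$, so that $rgr^{-1}=g^{-1}$. By the K\"unneth formula, the conjugation map
$$SO(3)\times(SO(3),1)\to(SO(3),1)$$
acts on rational $H^3$ in the same way as the projection to the second factor. Hence $\deg g=\deg g^{-1}=-\deg g$, and so $\deg g=0$.

A map $M\to SO(3)$ is determined up to homotopy by its degree and its class in $H^1(M;\Z/2)$. So each pattern accounts for at most $|H^1(M;\Z/2)|$ homotopy classes.
\end{proof}

\begin{thm}\label{finite.thm}
Up to isotopy, only finitely many overtwisted contact structures on $M$ fail to be disk-simple.
\end{thm}

\begin{proof}
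The homotopy class of $\xi'\#\xi_{-1}$ is determined by that of $\xi'$. So by Propositions \ref{sweep.prop} and \ref{finite.prop}, these structures lie in finitely many homotopy classes. Each class contains one overtwisted structure up to isotopy \cite{El1}.
\end{proof}

\section{Examples of Nonisotopic Overtwisted Disks}\label{floer.sec}

An overtwisted disk makes the Heegaard Floer contact cycle a boundary. We show that disjoint disks give homologous primitives of this cycle, and then find two disks that do not. All coefficients are in $\Z/2$.

\subsection{The complexes of a Legendrian graph}
Let $G$ be a Legendrian graph whose ribbon $R$ is a page of an open book supporting $\xi$, with monodromy $\phi$. Let $\mathcal E$ be its set of edges, and let $u_e\subset R$ be the cocore arc of $e$. For $S\subset\mathcal E$, let $M_S$ be the complement of a thin standard neighborhood of all the vertices and of the edges not in $S$. It is obtained from the product sutured manifold $R\times[0,1]$ by attaching a contact $2$-handle along the meridian of each $e\in S$. This meridian consists of $u_e$ on one side of the product and $\phi(u_e)$ on the other.

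Honda, Kazez and Mati\'c \cite{HKM} give an admissible diagram for $M_S$. Add to $R$ a band joining the ends of $u_e$, for each $e\in S$. Close up $u_e$ and a push-off of $\phi(u_e)$ across this band, obtaining curves $\alpha_e$ and $\beta_e$ that meet once in the band, at a point $x_e$. The resulting complex $C_S$ computes $SFH(-M_S)$, and the cycle $x=(x_e)$ represents the contact invariant.

Two opposite quadrants at $x_e$ meet the boundary of the diagram. As in \cite{HKM}, a nonnegative domain starting at a generator that contains $x_e$ must then vanish in all four quadrants. So for $S\subset S'$, appending the points $x_e$ identifies $C_S$ with a subcomplex of $C_{S'}$.

\begin{lem}\label{local.lem}
Let $S,T\subset\mathcal E$ be disjoint, and put
$$Q=C_{S\cup T}\Big/\sum_{e\in T}C_{S\cup T\setminus\{e\}} .$$
Suppose that $M_S$ is the boundary connected sum, along the sutures, of a sutured manifold $Y$ and a product $R_0\times[0,1]$, and that the meridians of the edges in $T$ lie on the product. Let $C_T^0$ and $Q^0$ be the complexes built in the same way from $R_0$ and these meridians alone. Then
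$$H(C_{S\cup T})\cong SFH(-Y)\otimes H(C^0_T),\qquad H(Q)\cong SFH(-Y)\otimes H(Q^0).$$
\end{lem}

\begin{proof}
Sutured Floer homology does not depend on the diagram, and it takes such boundary connected sums to tensor products \cite{Ju}. This gives the first isomorphism.

The generators of $Q$ are those that contain no $x_e$ with $e\in T$. A nonnegative domain between two of them has no corner at such an $x_e$ and vanishes in two opposite quadrants there, so it vanishes in all four. Hence $Q$ is the complex of the sutured diagram in which the band of each $e\in T$ is replaced by two disjoint bands, one carrying $\alpha_e$ and one carrying $\beta_e$.

The manifold of this diagram is obtained from $M_S$ by attaching product $1$-handles at the sutures, and then $2$-handles along the halves of the meridians, closed up over these $1$-handles. All of this takes place on the summand $R_0\times[0,1]$, where it produces the manifold of $Q^0$. This gives the second isomorphism.
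\end{proof}

\begin{lem}\label{inject.lem}
If the edges not in $S$ form a forest, then $H(C_S)\to H(C_{\mathcal E})$ is injective.
\end{lem}

\begin{proof}
Add the missing edges one at a time. The meridian of $e\notin S$ lies on a boundary sphere of $M_S$ with a single suture. So Lemma \ref{local.lem} applies with $T=\{e\}$, $Y=M_S$ and $R_0$ a disk. The model diagram is an annulus with two core curves meeting twice. Thus $H(C^0_T)$ has rank $2$ and $H(Q^0)$ has rank $1$. The homologies of $C_S$, $C_{S\cup\{e\}}$ and $Q$ then have ranks $r$, $2r$ and $r$ for some $r$, and the long exact sequence gives injectivity.
\end{proof}

\subsection{An open book for the sphere}
Let $R_0$ be a pair of pants with boundary circles $\partial_1,\partial_2,\partial_3$, and let $\tau_j$ be the positive Dehn twist along $\partial_j$. Put $\phi=\tau_1^{-1}\tau_2^{-1}\tau_3$. The manifold of this open book is surgery on a $0$-framed unknot with three meridians framed $1,1,-1$, which is $S^3$. Let $\eta$ be the supported contact structure.

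For $j=1,2$, let $u_j$ be disjoint arcs from $\partial_j$ to $\partial_3$. Let $\Theta=K_1\vee K_2$ be a Legendrian spine of the page in which $K_j$ has cocore $u_j$. The monodromy sends $u_j$ to the left at $\partial_j$. By (A8), both $S^3\setminus K_1$ and $S^3\setminus K_2$ are overtwisted.

Draw $R_0$ as a disk bounded by $\partial_3$ with two holes side by side, and with $u_1,u_2$ running horizontally outward from the holes. Starting at $\partial_3$, the push-off of $\phi(u_j)$ turns right and goes once around $\partial_3$, crossing $u_{3-j}$ at a point $z_j$. It then follows $u_j$ without crossing it, turns left, and goes once around $\partial_j$. Just before its end it crosses $u_j$ at a point $y_j$. We read off two facts.
\begin{enumerate}
\item[(a)] The complex $C^0_{\{j\}}$ is acyclic. Its generators are $x_j$ and $y_j$, and the only region that misses the boundary is a bigon joining them.
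\item[(b)] The complex $Q^0$ for $T=\{1,2\}$ is acyclic. Its generators are $\{y_1,y_2\}$ and $\{z_1,z_2\}$. In the octagon $R_0\setminus(u_1\cup u_2)$, the arcs from $z_1$ to $y_1$ and from $z_2$ to $y_2$ are parallel chords. The rectangle between them has vertices $y_1,z_2,y_2,z_1$, and it is the only region that misses the boundary.
\end{enumerate}

\begin{thm}\label{floer.thm}
If the Ozsv\'ath--Szab\'o invariant of $(M,\xi_0)$ is nonzero over $\Z/2$, then $\xi_0\#\xi_{-1}$ is not disk-simple.
\end{thm}

\begin{proof}
We prove this with $\eta$ in place of $\xi_{-1}$. The case of the standard sphere, together with (A7), then shows that $\eta=\xi_{-1}$.

Choose overtwisted disks $D\subset S^3\setminus K_2$ and $D'\subset S^3\setminus K_1$. Form $\xi=\xi_0\#\eta$ away from $\Theta\cup D\cup D'$. Suppose that $\xi$ is disk-simple. Then there is a chain $D=D_0,\dots,D_k=D'$ in which consecutive disks are disjoint.

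Let $G$ be the $1$-skeleton of a contact cell decomposition with very small cells, chosen to contain $\Theta$. Its ribbon is a page of a supporting open book \cite{Gi3,Et1}. Perturb the disks off the vertices of $G$.

{\it Step 1: the primitives along the chain agree.} Let $S(i)$ be the set of edges that meet $D_i$. Then $M_{S(i)}$ is overtwisted, so by (A8) there is $b_i\in C_{S(i)}$ with $\partial b_i=x$.

The product structure on the complement of $G$ is assembled from the $3$-cells, with the $2$-cells as product disks. So $u_e$ and $\phi(u_e)$ lie in the part of the ribbon that belongs to the cells adjacent to $e$. Since the cells are small, the curves for $S(i)$ and for $S(i+1)$ lie in disjoint parts of the diagram, separated by regions that meet the boundary. Therefore
$$C_{S(i)\cup S(i+1)}=C_{S(i)}\otimes C_{S(i+1)},\qquad \partial(b_i\otimes b_{i+1})=x\otimes b_{i+1}+b_i\otimes x .$$
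Summing over $i$, we see that $b_0+b_k$ is a boundary in $C_{\mathcal E}$.

{\it Step 2: the primitives at the two ends differ.} Let $T_j$ be the set of edges of $G$ in $K_j$, and choose $e_j\in T_j$. Put
$$S=\mathcal E\setminus(T_1\cup T_2),\qquad S_j=S\cup\{e_j\},\qquad S_{12}=S\cup\{e_1,e_2\}.$$
The manifold $M_S$ is the boundary connected sum of $R_0\times[0,1]$ and a copy of $(M,\xi_0)$ with some Darboux balls removed. It embeds in $(M,\xi_0)$, so $[x]\ne0$ in $H(C_S)$ by (A8).

By Lemma \ref{local.lem} and (a), $C_{S_j}$ is acyclic. Choose $c_j\in C_{S_j}$ with $\partial c_j=x$. Since $C_{S_1}\cap C_{S_2}=C_S$, there is a Mayer--Vietoris connecting map
$$H(C_{S_1}+C_{S_2})\to H(C_S).$$
It sends $[c_1+c_2]$ to $[x]$, so $[c_1+c_2]\ne0$. By Lemma \ref{local.lem} and (b), the inclusion of $C_{S_1}+C_{S_2}$ in $C_{S_{12}}$ is an isomorphism on homology. The edges not in $S_{12}$ form a tree. So by Lemma \ref{inject.lem}, $c_1+c_2$ is not a boundary in $C_{\mathcal E}$.

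Finally, $b_0$ and $c_1$ both lie in $C_{\mathcal E\setminus T_2}$. This complex is acyclic, because $M_{\mathcal E\setminus T_2}$ is $M_{S_1}$ with more balls removed. So $b_0+c_1$ is a boundary, and similarly so is $b_k+c_2$. This contradicts Step 1.
\end{proof}

\section{The Classification of Loose Legendrian Knots}\label{knots.sec}

As in \cite{CC}, a curve is {\it $V$-transverse} if it is nowhere tangent to $V$. We write $K^i$ for the result of adding $i$ pairs of kinks to $K$, and $L_i$ for the $|i|$-fold stabilization of $L$ with the sign of $i$. The next proposition uses only Lemmas \ref{disks.lem} and \ref{benn.lem} and (A6).

\begin{prop}\label{partition.prop}
Let $\xi$ be overtwisted, and let $\VK$ be a $V$-transverse isotopy class.
\begin{enumerate}
\item The sets $\OO_L$, for loose Legendrian $L\in\VK$, form a partition of $\OO(\xi)$. Two such knots are Legendrian isotopic if and only if their sets agree.
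\item If some Legendrian knot in $\VK$ has a Seifert surface $\Sigma$ with $\tb+|\rot|>-\chi(\Sigma)$, then each of these sets has one element.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The set $\OO_L$ is invariant under Legendrian isotopy. If $\OO_L$ meets $\OO_{L'}$, then after a contact isotopy of $L'$ the two knots miss a common overtwisted disk. By (A6) they are Legendrian isotopic.

It remains to find a Legendrian knot in $\VK$ that misses a given overtwisted disk $D$. Take $K\in\VK$. By (A6) there is a Legendrian knot $L\subset M\setminus D$ framed isotopic to $K$, and $K$ is $V$-transverse isotopic to some $L^i$. Stabilization is a bijection on formal Legendrian isotopy classes. So (A6) also gives $L'\subset M\setminus D$ such that $L'_{-i}$ is Legendrian isotopic to $L$. Then $L'_i$ misses $D$, and it is $V$-transverse isotopic to $(L'_{-i})^i$, hence to $K$.

(2) A $V$-transverse isotopy carries the Seifert surface along and preserves $\tb$ and $\rot$. So every Legendrian $L\in\VK$ satisfies the inequality. Stabilize $L$ until $\tb<0$, using the sign that preserves $\tb+|\rot|$. This can only enlarge $\OO_L$, and Lemma \ref{benn.lem} applies to the result.
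\end{proof}

\begin{thm}\label{class.thm}
Let $\xi$ be overtwisted, and let $\FK\cap\LC$ be nonempty.
\begin{enumerate}
\item If $\xi$ is disk-simple, the loose Legendrian knot types in $\FK\cap\LC$ form a torsor over $\Im\bar h_V/\Im\bar i_V$.
\item If $\xi$ is not disk-simple, then $\bar h_V=0$, and the loose knot types in $\FK\cap\LC$ are classified by $\OO_L$. They are in bijection with $\OO(\xi)$ if some knot in $\FK\cap\LC$ has a Seifert surface $\Sigma$ with $\tb+|\rot|>-\chi(\Sigma)$.
\end{enumerate}
\end{thm}

\begin{proof}
By (A6), the loose knots in $\FK\cap\LC$ are the loose Legendrian representatives of a set of $V$-transverse knot types, and this set is a torsor over $\Im\bar h_V/\Im\bar i_V$. If $\xi$ is disk-simple, each of these types contains exactly one loose knot type by Proposition \ref{partition.prop}. This proves (1).

Suppose that $\bar h_V\ne0$. Then $e(\xi)$ is nonzero on the class of a singular torus. By Gabai \cite[Corollary 6.18]{Ga}, this class has Thurston norm zero. So $e(\xi)$ is nonzero on an embedded sphere or torus, and $\xi$ is disk-simple by Lemma \ref{benn.lem}. In case (2), therefore, the torsor is a single $V$-transverse knot type, and Proposition \ref{partition.prop} gives the rest.
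\end{proof}

Together with Theorem \ref{finite.thm}, this proves Theorems \ref{A} and \ref{D}.

\begin{remark}
If $L$ lies in a Darboux ball, then $\OO_L=\OO(\xi)$, so $L$ is the only loose knot in its $V$-transverse class. It is remarked in \cite{EF} that loose unknots with $\tb<0$ are determined up to Legendrian isotopy by $\tb$ and $\rot$. When $\xi$ is not disk-simple, Theorem \ref{class.thm} shows that this remark needs the further assumption $\tb+|\rot|\le-1$.
\end{remark}

The knots in our last theorem are the clasped fibers used in \cite{CC}.

\begin{thm}\label{index.thm}
Let $F$ be a closed oriented surface of genus at least $2$, and let $n\ge1$. There are a contact structure on $F\times S^1$ and classes $\FK$, $\LC$ with $\Im\bar h_V=\Z$ and $\Im\bar i_V=n\Z$, such that $\FK\cap\LC$ contains exactly $n$ loose Legendrian knot types.
\end{thm}

\begin{proof}
Choose a nonseparating simple closed curve $l\subset F$, and a surjection $f:\pi_1(F)\to\Z$ with $f(l)=n$. Let $\xi$ be overtwisted, with Euler class twice the product of $f\in H^1(F)$ and the generator of $H^1(S^1)$. Let $A$ be an annular neighborhood of $l$. Form $K\subset A\times S^1$ from a fiber by pushing a finger once around $l$ and passing it through the fiber. Let $\FK$ and $\LC$ be the classes of a Legendrian representative of $K$.

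For a loop in $\FC$, let $\rho\in\pi_1(F)$ be the projection of the path of the basepoint. The swept torus is homologous to $\rho\times S^1$, so $\bar h_V$ takes the value $\pm f(\rho)$. The class $\FC$ contains a framed fiber, which can be dragged around any $\rho$. Hence $\Im\bar h_V=\Z$. Rotating $A$ once gives a loop in $\FK$ with $\rho=l$, so $n\in\Im\bar i_V$.

Conversely, embed the cover $\widetilde F\times S^1=\R^2\times S^1$ in $\R^3$ so that the fibers are unlinked. The lifts $K_g$ of $K$, for $g\in\pi_1(F)$, satisfy $\operatorname{lk}(K_g,K_h)\ne0$ exactly when $g^{-1}h=l^{\pm1}$. A self-isotopy of $K$ lifts to an isotopy of this link that takes $K_g$ to $K_{g\rho}$. Hence $\rho^{-1}l\rho=l^{\pm1}$. In the surface group this forces $\rho$ to be a power of $l$, so $\Im\bar i_V=n\Z$.

Since $\bar h_V\ne0$, case (1) of Theorem \ref{class.thm} applies and gives the count.
\end{proof}

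\section{Appendix: Results Used}

The {\it Legendrian realization} of attaching arcs and the {\it rounding of corners} of convex surfaces are used throughout as in \cite{Ho1}.

{\bf (A1)} \cite{Gi1,El2} Every foliation divided by the dividing set of a convex surface is realized by an isotopy of that surface within an invariant neighborhood. A tight contact structure on a ball is determined, up to isotopy rel boundary, by the characteristic foliation of the boundary.

{\bf (A2)} \cite{Gi2} A convex sphere has a tight neighborhood if and only if its dividing set is connected. Any other closed convex surface has one if and only if no dividing curve is contractible.

{\bf (A3)} \cite{Ho1,Ho2} Consider an attaching arc on a convex sphere with connected dividing set. The bypass move from exactly one of the two sides leaves the dividing set connected. On that side the bypass is called {\it trivial}. It exists in every collar, and attaching it gives an invariant layer. If bypasses exist along the same arc on both sides, then every neighborhood of their union is overtwisted.

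{\bf (A4)} \cite{Co,Ho2} Let two convex surfaces with the same Legendrian boundary be smoothly isotopic rel boundary, in a contact manifold that need not be tight. Then they are joined by a finite sequence of such surfaces in which consecutive ones cobound a single bypass layer. This layer is a bypass attachment when viewed from either side.

{\bf (A5)} \cite[Theorem 4.4]{FT}, \cite{DG2} Smoothly isotopic Legendrian knots in a contact $3$-manifold become Legendrian isotopic after sufficiently many stabilizations. The proof by Reidemeister moves in Darboux charts is local, and it applies equally to a system of disjoint arcs whose ends are held fixed.

{\bf (A6)} Let $D$ be an overtwisted disk. Every formal Legendrian knot is formally isotopic to a Legendrian knot in $M\setminus D$, and formally isotopic Legendrian knots in $M\setminus D$ are Legendrian isotopic \cite[Theorem 7.19]{CE}. The following facts are from \cite{CC}.
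\begin{itemize}
\item A $V$-transverse isotopy yields a formal Legendrian isotopy.
\item The operation $K\mapsto K^i$ is a transitive $\Z$-action on the $V$-transverse knot types in $\FK$. Those in a given $V$-transverse homotopy class form a torsor over $\Im\bar h_V/\Im\bar i_V$.
\item The knots $(L_{-i})^i$ and $L_i$ are $V$-transverse isotopic.
\item By Gromov's $h$-principle, Legendrian curves that are $V$-transverse homotopic are homotopic through Legendrian immersions.
\end{itemize}

{\bf (A7)} \cite{Vo} In every overtwisted contact structure on $S^3$ other than $\xi_{-1}$, Legendrian unknots are determined up to Legendrian isotopy by $\tb$ and $\rot$. By Proposition \ref{partition.prop}, these structures are disk-simple in our sense.

{\bf (A8)} \cite{HKM} The contact invariant in sutured Floer homology vanishes for overtwisted manifolds. It is nonzero for a manifold with convex boundary that embeds in a closed contact manifold with nonzero Ozsv\'ath--Szab\'o invariant. A partial open book whose monodromy sends some arc to the left supports an overtwisted structure.

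\end{document}
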